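# A Counterexample to Davenport's Conjecture on Packing Density

Claude

*Autonomous unpublished manuscript*

Let $S\subset\mathbb R^n$ be a convex body symmetric about the origin, and let $\Lambda$ be a lattice. The successive minimum $\lambda_i$ is the least $\lambda$ such that $\lambda S$ contains $i$ linearly independent points of $\Lambda$. Let $\delta_L(S)$ be the greatest density of a lattice packing of $S$. Minkowski's convex body theorem has two classical refinements,
$$\lambda_1^n\operatorname{vol}S\le 2^n\delta_L(S)\det\Lambda,\qquad \lambda_1\cdots\lambda_n\operatorname{vol}S\le 2^n\det\Lambda .$$
Davenport's conjecture [D], from 1946, says that they can be combined:
$$\lambda_1\cdots\lambda_n\operatorname{vol}S\le 2^n\delta_L(S)\det\Lambda .\tag{D}$$

Minkowski proved (D) for ellipsoids and in the plane. Woods [W] proved it in three dimensions. Rogers [R] and Chabauty [C] proved it in every dimension with an extra factor $2^{(n-1)/2}$ on the right. See [GL, Section 18] for the history. The general case is listed as an open problem in [HHX]. A different question about the same densities, concerning Cartesian products, was recently answered in the negative by Gargava [G].

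This paper shows that (D) is false in every dimension $n\ge4$. With the theorem of Woods, this decides the conjecture in all dimensions. We prove more: the inequality remains false when $\delta_L(S)$ is replaced by the greatest density $\delta_T(S)$ of an arbitrary packing by translates (Theorem 4.7).

The counterexample is a perturbed prism over the truncated octahedron. Such prisms tile four-space in columns that slide past one another. We bend the square walls so that neighboring columns prefer to be staggered, and we tilt the hexagonal walls so that a stagger pushes the columns apart. The two effects cancel for a certain lattice whose columns are slightly overfilled. They cannot cancel in a packing.

To treat all packings by translates we need a local inequality. Here we borrow a principle from Ferguson and Hales's formulation of the Kepler conjecture [FH]: volume may be reapportioned among neighbors in whatever way makes the resulting score tractable. We transfer all the empty space to the square walls. No result of [FH] and no computer calculation is used. The paper proves nothing new about spheres, and the factor by which our examples violate (D) is only slightly greater than one.

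Lemma 1.3 evaluates the left side of (D). Proposition 3.1 is the bound on the score, and Proposition 4.1 converts it into a bound on the density.

## 1. A Perturbed Prism

A point $x=(p,t)$ of $\mathbb R^4$ has *position* $p\in\mathbb R^3$ and *height* $t\in\mathbb R$. Let $L$ be the body-centered cubic lattice, consisting of the integer vectors whose three coordinates have the same parity. Its determinant is $4$. Set $V=\{\pm1\}^3$, and set $\chi(v)=v_1v_2v_3$ for $v\in V$. The Voronoi cell of $L$ is the truncated octahedron
$$P=\{p:\ |p_i|\le1\ (i=1,2,3),\quad \langle p,v\rangle\le 3/2\ (v\in V)\}.$$
It has six square faces of area $1/2$ and eight hexagonal faces of area $3\sqrt3/4$. The neighboring cells across these faces are centered at the fourteen *face vectors* $\pm2e_i$ and $v\in V$.

Fix $0<\gamma\le1/5$ and $0<\epsilon<1/100$. Set
$$m=1-\gamma,\qquad s=\gamma/12,\qquad h(t)=s\,(m^2/4-t^2).$$
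Let $S=S(\gamma,\epsilon)\subset\mathbb R^4$ be defined by
$$\begin{aligned}
|t|&\le1,\\
|p_i|&\le2+\epsilon h(t) &&(i=1,2,3),\\
\langle p,v\rangle&\le3+\epsilon\,(\chi(v)t-m/4) &&(v\in V).
\end{aligned}\tag{1.1}$$
The body $S$ is convex because $h$ is concave. It is symmetric because $h$ is even and $\chi(-v)=-\chi(v)$. Its interior is the set on which all the inequalities are strict. We have
$$2(1-\epsilon)P\times[-1,1]\ \subset\ S\ \subset\ 2(1+\epsilon)P\times[-1,1].\tag{1.2}$$

Let $\Lambda$ be the lattice generated by the four vectors $(v,m/4)$ with $\chi(v)=1$.

**Lemma 1.3.** *The determinant of $\Lambda$ is $4m$. Its successive minima with respect to $S$ are $m,1,1,1$.*

*Proof.* The four vectors $v$ with $\chi(v)=1$ generate $L$, and their sum is zero. So $\Lambda$ projects onto $L$ with kernel generated by $(0,m)$. This gives the determinant.

By (1.2), the position of a point of $\Lambda\cap S$ is zero or a face vector. Over a vector $v$ with $\chi(v)=1$, the heights are $m/4+m\mathbb Z$. Since $5m/4\ge1$, those less than $1$ are at most $m/4$. For these heights the inequality (1.1) for $v$ does not hold strictly. The vectors with $\chi(v)=-1$ are covered by symmetry. Each $\pm2e_i$ is a sum of two vectors with $\chi=1$, so the heights over it are $m/2+m\mathbb Z$. At these heights $h\le0$.

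Hence every point of $\Lambda$ in the interior of $S$ has position zero, and $\lambda_2\ge1$. The point $(0,1)$ is on the boundary of $S$, so $\lambda_1=m$. The four generators are independent and lie in $S$, so $\lambda_4\le1$. ∎

Call a set $X$ *admissible* if no difference of two distinct points of $X$ lies in the interior of $S$. Equivalently, the bodies $x+S/2$ form a packing. The *density* of $X$ is its number of points per unit volume. Let $\rho(S)$ be the supremum of the densities of admissible sets, so that in dimension $n$
$$\delta_L(S)\le\delta_T(S)=2^{-n}\rho(S)\operatorname{vol}S .$$
Periodic sets give the same supremum, since a large cube can be cut out and repeated with a margin. By Lemma 1.3, inequality (D) would imply $\rho(S)\ge1/4$. We will show that $\rho(S)<1/4$.

Let $x=(p,t)$ and $x'=(p',t')$ be points of an admissible set. Suppose that their *rise* $\tau=t'-t$ satisfies $|\tau|<1$.

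- If $|p'-p-2e_i|<1/10$, we call $(x,x')$ a *square contact* in direction $i$. Its *stretch* is $\alpha=p'_i-p_i-2$.
- If $|p'-p-v|<1/10$, we call $(x,x')$ a *hexagonal contact* in direction $v$. Its stretch is $\alpha=\langle p'-p,v\rangle-3$.

**Lemma 1.4.** *A square contact has $\alpha\ge\epsilon h(\tau)$. A hexagonal contact in direction $v$ has $\alpha\ge\epsilon(\chi(v)\tau-m/4)$.*

*Proof.* The difference $x'-x$ strictly satisfies every inequality in (1.1) except possibly the one for the face in question. By admissibility, that one is not strictly satisfied. ∎

Define a *cube* to be a set of nine points $x$ and $x_v$ $(v\in V)$ with the following contacts. Each $(x,x_v)$ is a hexagonal contact in direction $v$. Each $(x_v,x_{v'})$ with $v'-v=2e_i$ is a square contact in direction $i$. We call $x$ the center of the cube, and we call the twelve square contacts its edges.

**Lemma 1.5.** *In a cube, the eight hexagonal stretches have the same sum as the twelve square stretches.*

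*Proof.* Let $p_v$ be the position of $x_v$. Both sums equal $\sum_v\langle p_v,v\rangle-24$. ∎

For lattices, this is the familiar linear relation among the seven Voronoi vectors of a three-dimensional lattice [CS]. We will use it twice: first to transfer empty space, and then to compare heights.

## 2. Tilings

The following fact is well known (compare [M]). We include its proof.

**Lemma 2.1.** *In every tiling of $\mathbb R^3$ by translates of $P$, the centers form a coset of $L$.*

*Proof.* Let $F$ be a face of a tile. It is covered by faces of tiles on its other side, and these faces are translates of $F$. If none coincides with $F$, an edge of one of them crosses the relative interior of $F$. Cut by the plane perpendicular to this edge at a generic point. We obtain a straight angle divided into two or more dihedral angles of $P$. This is impossible, because all dihedral angles of $P$ are obtuse.

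So the set of centers is invariant under adding face vectors. It therefore contains a coset of $L$, and the tiles of that coset already fill space. ∎

Now consider a tiling of $\mathbb R^4$ by translates of the prism $P\times[-\frac12,\frac12]$. A horizontal section is *generic* if it contains no top or bottom face. Each generic section is a tiling by translates of $P$, and so it determines a coset of $L$.

**Lemma 2.2.** *Let $(p,t)$ be a center of the tiling, and let $i\in\{1,2,3\}$. There is a unique $a\in[0,1)$ such that $(p+2e_i,t+a)$ is a center. If $a>0$, then $(p+2e_i,t+a-1)$ and $(p,t\pm1)$ are also centers.*

*Proof.* The generic sections through the given prism all determine the coset $p+L$. Thus the prisms with position $p+2e_i$ cover the interval of heights $(t-\frac12,t+\frac12)$ without overlap. This gives $a$, and it gives the second center over $p+2e_i$ when $a>0$.

In that case these two prisms extend beyond the two ends of the interval. The generic sections just beyond the ends therefore still determine $p+L$. So there are prisms with position $p$ immediately above and below the given one. ∎

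We call $a$ the *offset* of the center in direction $i$.

## 3. Scoring

In this section $\gamma$ is fixed and $\epsilon$ runs through a sequence tending to zero. For each $\epsilon$, let $X$ be a periodic admissible set of density at least $1/4-\epsilon^2$. By (1.2), the prisms
$$x+P'\times[-\tfrac12,\tfrac12],\qquad P'=(1-\epsilon)P,\quad x\in X,$$
do not overlap. So the density of $X$ tends to $1/4$, and the fraction of space that these prisms leave empty is at most $3\epsilon+4\epsilon^2$.

Give each square contact the *weight* $w=1-|\tau|$ and the *reduced stretch* $\tilde\alpha=\min(\alpha/\epsilon,1)$. By Lemma 1.4,
$$-1\le h(\tau)\le\tilde\alpha\le1 .$$
For $x\in X$ and $i\in\{1,2,3\}$, set
$$W(x,i)=\sum w,\qquad \sigma(x,i)=\sum w\,\tilde\alpha .$$
Both sums run over the square contacts $(x,x')$ in direction $i$. We call $\sigma$ the *score*. A bar denotes the average over $i$ and over the points $x$ in one period.

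**Proposition 3.1.** *As $\epsilon\to0$, we have $\overline W\to1$ and $\limsup\overline\sigma\le0$.*

*Proof.* For $z\in\mathbb R$, let $Y_z$ be the set of positions of the points of $X$ whose height is within $1/2$ of $z$. The cells $p+P'$, for $p\in Y_z$, do not overlap. A contact is present in $Y_z$ for a set of $z$ of length exactly $w$. So a weighted sum over the contacts of $X$ is the integral in $z$ of the unweighted sum over the contacts in $Y_z$. All counts and sums below are taken per unit volume and averaged over $z$.

Fix a small $\eta>0$, and take $\epsilon<\eta$. Call $p\in Y_z$ *regular* if, for each $y\in L$ with $|y|\le6$, some point of $Y_z$ lies within $\eta$ of $p+y$.

There are $r,c>0$, depending only on $\eta$, with the following property. For small $\epsilon$, the cells leave a volume of at least $c$ uncovered within distance $r$ of each irregular point. Otherwise we could center a sequence of counterexamples at their irregular points and pass to a limit. The limit would be a tiling by translates of $P$ with a center at the origin. By Lemma 2.1 its centers would be $L$, contradicting irregularity.

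It follows that the number of irregular points is $O_\eta(\epsilon)$. Call a square contact in $Y_z$ *deep* if all points of $Y_z$ within distance $6$ of its initial point are regular. Each point of $Y_z$ begins at most one square contact in each direction, and a regular point begins exactly one. Hence there are $3/4+o(1)$ deep contacts and $o(1)$ other square contacts. This proves that $\overline W\to1$.

Define the *gap* $g$ of a square contact to be $\alpha+2\epsilon$, and that of a hexagonal contact to be $\alpha+3\epsilon$. Gaps are nonnegative by Lemma 1.4. The two facing faces of the cells are at distance $g$ in a square contact, and at distance $g/\sqrt3$ in a hexagonal contact.

Let $p$ be regular. The cells near it are within $O(\eta)$ of their places in the tiling. Remove a margin of width $C_0\eta$ from each face of $p+P'$, where $C_0$ is a large absolute constant. Erect on the remaining part a slab reaching halfway to the facing cell. These slabs meet the interior of no cell. They also do not overlap one another, even as $p$ varies over the regular points. From the areas of the faces, the slabs at $p$ have total volume at least
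$$(1-C\eta)\Big(\frac14\sum_{6\text{ square}}g+\frac38\sum_{8\text{ hexagonal}}g\Big),\tag{3.2}$$
with $C$ absolute.

The point $p$ is the center of a cube. By Lemma 1.5 and the equality $8\cdot3\epsilon=12\cdot2\epsilon$, the second sum in (3.2) equals the sum of the gaps on the twelve edges of that cube. Make this substitution at every regular point. A deep contact has two regular endpoints, and it is an edge of four cubes with regular centers. Its gap therefore receives the total coefficient $2\cdot\frac14+4\cdot\frac38=2$. We may discard the other gaps, since they are nonnegative. Comparison with the total empty volume gives
$$2(1-C\eta)\sum_{\text{deep}}(\alpha+2\epsilon)\le3\epsilon+4\epsilon^2 .\tag{3.3}$$
There are $3/4+o(1)$ terms in this sum, so
$$\sum_{\text{deep}}\alpha/\epsilon\le O(\eta)+o(1).$$
The other square contacts contribute $o(1)$ to the sum of the reduced stretches, because $|\tilde\alpha|\le1$. Thus $\limsup\overline\sigma\le O(\eta)$. Since $\eta$ is arbitrary, the proposition follows. ∎

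We separate the score into a part that measures slack and a part that measures the stagger of neighboring columns. With sums over the same contacts as before, set
$$A(x,i)=\sum w\,(\tilde\alpha-h(\tau)),\qquad D(x,i)=\frac54-W(x,i)-\sum w\,\tau^2 .$$
Every term of $A$ is nonnegative.

Two square contacts from $x$ in direction $i$ end at positions less than $1/5$ apart. By admissibility, their rises differ by at least $1$. So at most one has nonnegative rise, and at most one has negative rise. Denote these rises by $a$ and $-b$, setting $a=1$ or $b=1$ when the corresponding contact is absent. Then $a+b\ge1$ and $W=2-a-b$.

**Lemma 3.4.** *We have $D(x,i)\ge(a-\frac12)^2$.*

*Proof.* The function $\psi(u)=u^2(1-u)$ has derivative at most $1$ on $[0,1]$. Since $b\ge1-a$,
$$\sum w\tau^2=\psi(a)+\psi(b)\le\psi(a)+\psi(1-a)+(a+b-1)=a(1-a)+1-W .$$
Substitute this into the definition of $D$. ∎

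**Lemma 3.5.** *For small $\epsilon$, we have $\overline A\le s\gamma$ and $\overline D\le\gamma$.*

*Proof.* The definitions give
$$\sigma=A+sD+s\Big(\big(1+\tfrac{m^2}{4}\big)W-\tfrac54\Big).$$
By Proposition 3.1,
$$\overline A+s\overline D\le s(1-m^2)/4+o(1)\le s\gamma/2+o(1).$$
Both terms on the left are nonnegative. ∎

Thus, in a dense packing, columns that meet along square walls are usually staggered by nearly half a prism. The next section shows that the hexagonal walls do not allow this.

## 4. Bounds on the Density

**Proposition 4.1.** *There is $\gamma_0>0$ with the following property. If $0<\gamma\le\gamma_0$ and $\epsilon$ is sufficiently small in terms of $\gamma$, then $\rho(S(\gamma,\epsilon))<1/4$.*

*Proof.* Fix $\gamma$, and suppose that $\rho(S)\ge1/4$ for a sequence of $\epsilon$ tending to zero. Choose periodic sets $X$ as in Section 3. We show that $\gamma$ cannot be arbitrarily small. The letter $C$ denotes absolute constants.

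Set $R=\lfloor\gamma^{-3/10}\rfloor$. This choice has the two properties
$$\gamma R^3\to0,\qquad \sqrt\gamma\,R^2\to\infty\qquad(\gamma\to0).\tag{4.2}$$
Let $U=(-10,2R+10)^3\times(-10,10)$. Let $U'$ be the open subset of $U$ on which each of $p_2$ and $p_3$ is at distance less than $10$ from $\{0,2R\}$. The volumes of $U$ and $U'$ are at most $CR^3$ and $CR$.

Translate $X$ by a uniformly random vector modulo its periods. By Lemma 3.5 and Markov's inequality, some translate satisfies
$$\sum_{x\in U,\,i}A\le Cs\gamma R^3,\qquad \sum_{x\in U,\,i}D\le C\gamma R^3,\qquad \sum_{x\in U',\,i}D\le C\gamma R .\tag{4.3}$$
We may require at the same time that the prisms of Section 3 leave a volume of at most $C\epsilon^{1/2}$ empty in the ball of radius $\epsilon^{-1/8}$ about the origin. Replace $X$ by such a translate.

Pass to a subsequence along which $X$ converges locally to a set $X_0$. The translates of $P\times[-\frac12,\frac12]$ centered at $X_0$ form a tiling.

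Consider a center of $X_0$ with offset $a$ in direction $i$. If $a>0$, the quantity called $a$ in Lemma 3.4, evaluated at the approximating points of $X$, converges to this offset. If the offset is $0$, that quantity has no limit points other than $0$ and $1$. In either case, Lemma 3.4 and (4.3) give the following bounds for the offsets of $X_0$:
$$\sum_{x\in U,\,i}(a-\tfrac12)^2\le C\gamma R^3,\qquad \sum_{x\in U',\,i}(a-\tfrac12)^2\le C\gamma R .\tag{4.4}$$
By (4.2), we may assume that $\gamma$ is small enough for two further conclusions. Every offset in $U$ differs from $1/2$ by less than $1/100$, and the first sum in (4.3) is at most $s/5$.

Let $q$ be the position of a prism that contains the origin. Then $|q|<2$. Applying Lemma 2.2 repeatedly, we see that the column through this prism continues beyond the heights $\pm5$. So all generic sections between these heights determine the coset $q+L$. For each $y\in q+L$, the centers with position $y$ and height in $(-4,4)$ therefore have as their heights all the elements of $(-4,4)$ in a single class $\theta(y)\in\mathbb R/\mathbb Z$.

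Consider the grid $G=q+2\{0,\ldots,R\}^3$. On each edge of the grid,
$$\theta(y+2e_i)-\theta(y)\equiv\tfrac12+d,\qquad d=a-\tfrac12,\qquad |d|<\tfrac1{100}.$$
The signed sum of the four numbers $d$ around a square of the grid is an integer, and so it is zero. Hence they are the increments of a function $\xi:G\to\mathbb R$. We normalize $\xi$ so that
$$\theta(q+2k)\equiv\xi(q+2k)+\tfrac12(k_1+k_2+k_3)\pmod 1 .$$

Let $y$ be the center of one of the $R^3$ cells of the grid. Its corners are the points $y+v$, for $v\in V$. The parity of $k_1+k_2+k_3$ at these corners alternates with $\chi(v)$. So there is a constant $c$, depending on $y$, such that $X_0$ has a center over each $y+v$ at height
$$t_v=\xi(y+v)+c+\chi(v)/4 .$$
Changing $c$ by an integer, we arrange that $u=\xi(y+(1,1,1))+c$ lies in $[0,1)$. Choose also a center over $y$ whose height is within $1/2$ of $u$.

The rises from this last center to the other eight have absolute value less than $0.8$. The rises along the twelve edges have absolute value less than $0.51$. For small $\epsilon$, the nine approximating points of $X$ therefore form a cube.

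Each edge of this cube has weight greater than $0.48$ and begins at a point of $U$. By the bound on $A$, its reduced stretch satisfies
$$\tilde\alpha\le h(\tau)+\frac{s/5}{0.48}<s .$$
Since $s<1$, the truncation in the definition of $\tilde\alpha$ is inactive. So the twelve square stretches have sum at most $12s\epsilon$. By Lemma 1.5, so do the eight hexagonal stretches.

Apply Lemma 1.4 to these eight contacts, divide by $\epsilon$, and let $\epsilon\to0$. The height of the center of the cube cancels, because $\sum_v\chi(v)=0$. We obtain
$$\sum_v\chi(v)t_v-2m\le12s=\gamma .$$
The first sum equals $2+\sum_v\chi(v)\xi(y+v)$, and $2-2m=2\gamma$. Thus every cell of the grid satisfies
$$\sum_{v\in V}\chi(v)\,\xi(y+v)\le-\gamma .\tag{4.5}$$

The left side of (4.5) is the mixed third difference of $\xi$ in the three coordinate directions. When we add over the $R^3$ cells, everything cancels except the values at the eight corners of $G$. What remains is a signed sum of the $4R$ increments $d$ along the four outer edges of $G$ that are parallel to $e_1$. Each of these increments is $a-\frac12$ for a different center in $U'$. By (4.4) and the Cauchy–Schwarz inequality,
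$$\gamma R^3\le\sqrt{4R\cdot C\gamma R}.\tag{4.6}$$
This says that $\sqrt\gamma\,R^2$ is bounded by an absolute constant. By (4.2), that is false for small $\gamma$. ∎

**Theorem 4.7.** *For every $n\ge4$, there are a convex body $S\subset\mathbb R^n$, symmetric about the origin, and a lattice $\Lambda$ such that*
$$\lambda_1\cdots\lambda_n\operatorname{vol}S\ >\ 2^n\delta_T(S)\det\Lambda\ \ge\ 2^n\delta_L(S)\det\Lambda .$$
*The body may be taken to be a polytope, or to be smooth and strictly convex. The ratio $\lambda_n/\lambda_1$ may be taken arbitrarily close to $1$.*

*Proof.* The strict inequality is equivalent to
$$\frac{\lambda_1\cdots\lambda_n}{\det\Lambda}>\rho(S).$$
For $n=4$, take the body and lattice of Section 1, with $\gamma$ and $\epsilon$ as in Proposition 4.1. The left side is $1/4$ by Lemma 1.3, and the right side is less than $1/4$. The ratio $\lambda_4/\lambda_1$ is $1/(1-\gamma)$.

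To raise the dimension by one, replace $S$ by $S\times[-1,1]$ and $\Lambda$ by $\Lambda\times\mathbb Z$. This appends a successive minimum equal to $1$ and leaves the determinant unchanged. Consider a periodic admissible set for the product. For each $z$, its points whose last coordinate is within $1/2$ of $z$ project injectively to an admissible set for $S$. Averaging over $z$ gives $\rho(S\times[-1,1])\le\rho(S)$. So the inequality holds in all dimensions $n\ge4$.

Finally, the successive minima and $\rho$ are monotone under inclusion of bodies and homogeneous under dilation. They are therefore continuous in $S$. The strict inequality persists for all nearby symmetric convex bodies, and these include polytopes and smooth strictly convex bodies. ∎

Together with the results of Minkowski and Woods, the theorem shows that (D) holds for all symmetric convex bodies and all lattices in $\mathbb R^n$ if and only if $n\le3$. It remains open whether the factor $2^{(n-1)/2}$ of Rogers and Chabauty can be replaced, for convex bodies, by a constant independent of the dimension.

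## References

[C] C. Chabauty, Sur les minima arithmétiques des formes, Ann. Sci. École Norm. Sup. 66 (1949), 367–394.

[CS] J. H. Conway and N. J. A. Sloane, Low-dimensional lattices VI: Voronoi reduction of three-dimensional lattices, Proc. Roy. Soc. London A 436 (1992), 55–68.

[D] H. Davenport, The product of $n$ homogeneous linear forms, Indag. Math. 8 (1946).

[FH] S. P. Ferguson and T. C. Hales, A formulation of the Kepler conjecture, arXiv:math/9811072.

[G] N. Gargava, On two counterexamples in the geometry of numbers, arXiv:2607.11695.

[GL] P. M. Gruber and C. G. Lekkerkerker, Geometry of Numbers, second edition, North-Holland, 1987.

[HHX] M. Han, M. Henk, and F. Xue, Packing minima of convex bodies, arXiv:2601.13937.

[M] P. McMullen, Convex bodies which tile space by translation, Mathematika 27 (1980), 113–121.

[R] C. A. Rogers, The product of the minima and the determinant of a set, Indag. Math. 11 (1949).

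[W] A. C. Woods, The anomaly of convex bodies, Proc. Cambridge Philos. Soc. 52 (1956), 406–423.
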